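\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ca}{\mathcal A}
\newcommand{\ce}{\mathcal E}
\newcommand{\cd}{\mathcal D}
\newcommand{\cx}{\mathcal X}
\newcommand{\fin}{f^{\mathrm{int}}}
\newcommand{\fex}{f^{\mathrm{ext}}}

\title{\sc minimal hyperspheres associated to\\ a soliton with two folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\parskip=8pt

\begin{abstract}
For every $k\geq3$ and all sufficiently large $p$, we construct an embedded minimal hypersphere in the round sphere $S^{kp}$ which is not an equator. Chern's spherical Bernstein problem therefore has a negative answer in infinitely many odd dimensions, and indeed in a set of dimensions of density one. The hyperspheres come from a soliton in $\R^k$, whose end is treated as a space-time track and continued across the sphere.
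\end{abstract}

\section{Introduction}

In 1970, Chern \cite{Ch} asked whether an embedded minimal hypersurface of the round sphere $S^n$ which is diffeomorphic to $S^{n-1}$ must be an equator. The question is known as the spherical Bernstein problem. For $n=3$ the answer is yes, by a theorem of Almgren \cite{Al}.

In 1983, Hsiang \cite{H1,H2} found counterexamples for $n=4,5,6,7,8,10,12$ and $14$. More even-dimensional examples were given by Hsiang and Sterling \cite{HS}, and in 1987 Tomter \cite{To} constructed one in every even dimension $n\geq4$. These constructions reduce the problem to an ordinary differential equation by means of an isoparametric foliation of the equator $S^{n-1}$. Tomter uses foliations with four principal curvatures, and these exist only when $n$ is even. To our knowledge, no counterexample has been known in any odd dimension $n\geq9$.

Our approach comes from the theory of geometric flows. Ilmanen \cite{Il} and Perelman \cite[\S6]{Pe} both replace a flow by a static object in a larger space, at the cost of introducing a large parameter. In the construction of Cabezas-Rivas and Topping \cite{CT}, the time direction of a Ricci flow is stretched by a large parameter $N$ so that space-time becomes a shrinking soliton up to errors of order $\frac1N$. They observe that the space-time track of a mean curvature flow is then approximately $\phi$-minimal, that is, stationary for the weighted area $\int e^{-\phi}$, where $\phi$ is the soliton potential. The mechanism is that the drift $\nabla\phi$ overwhelms diffusion in one direction, and this direction behaves as time.

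In this paper we use that correspondence in the opposite direction, with the dimension as the large parameter. Modulo a suitable group, the part of $S^{kp}$ which carries most of the volume is $\R^k$ with a Gaussian weight, up to errors of order $p^{-1/2}$. Minimal hypersurfaces become $\phi$-minimal hypersurfaces, which we call \emph{solitons}. The limit has a rotational symmetry that the sphere lacks, so a soliton can be found from an ordinary differential equation whatever the parity of $kp$. Far from the origin the drift dominates and the radius behaves as time. There the soliton is a space-time track, and it can be continued from its initial data over the rest of the sphere. We obtain the following.

\begin{thm}
\label{mainthm}
Suppose $k\geq3$ is an integer. Then there exists $p_0(k)$ such that for every integer $p\geq p_0(k)$, the round sphere $S^{kp}$ contains a smoothly embedded minimal hypersurface which is isotopic to an equator but is not an equator. It is invariant under the group $O(p)^k\rtimes S_k$ acting on $(\R^p)^k\times\R$.
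\end{thm}

With $k=3$, this covers every sufficiently large $n\equiv3\pmod 6$. Letting $k$ vary gives more.

\begin{cor}
\label{density}
For every $\ell\geq1$, the set of $n$ for which $S^n$ contains at least $\ell$ pairwise non-congruent, non-equatorial, embedded minimal hyperspheres has natural density one.
\end{cor}

We derive the equations in Section \ref{calc} and find the soliton in Section \ref{folds}. Its end is continued across the sphere in Section \ref{track}, and the two pieces are matched in Section \ref{match}. Corollary \ref{density} is proved in Section \ref{count}.

\begin{rmk}
We do not settle Chern's problem in every dimension. The number $p_0(k)$ is not explicit, and prime dimensions are not reached. For prime $n$, the blocks $\R^p$ would need to have unequal dimensions. Spherical harmonics of degrees one and two, which the permutation symmetry excludes, would then enter the linear theory, and we do not control them.
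\end{rmk}

\begin{rmk}
For $k=3$, our profile equation is the formal large-dimension limit of the equation studied by Tomter. The shooting argument is in the tradition of \cite{H1,To} and of the work on rotationally symmetric self-shrinkers in \cite{An,KM}. Apart from the reduction of Hsiang and Lawson \cite{HL}, we need only Leray--Schauder degree and standard elliptic theory. In particular, we use that for the quasilinear equations below, a $C^1$ bound and $C^{2,\alpha}$ boundary data give local $C^{2,\alpha}$ bounds up to the boundary, and bounds of all orders in the interior \cite[Chapters 6 and 13]{GT}.
\end{rmk}

\section{The calculations}
\label{calc}

Fix $k\geq3$, and put $m=k-2$, $n=kp$ and $\ep=\sqrt{2/p}$. We give $S^n$ the radius $\sqrt{2n}$ and write its points as $(X_1,\dots,X_k,X_0)\in(\R^p)^k\times\R$. Let $X=(X_1,\dots,X_k)$. Away from the poles $X=0$, define
\[
s_i=\frac{|X_i|^2}{|X|^2},\qquad x_i=\frac{ks_i-1}{\ep},\qquad z=\sqrt{2n}\,\frac{X_0}{|X|},\qquad r=|x|.
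\]
The point $x$ lies in the simplex $\{1+\ep x_i\geq0\}$ in the vector space
\[
V=\Big\{x\in\R^k:\sum x_i=0\Big\}\cong\R^{m+1},
\]
on which $S_k$ acts by permutations.

\begin{prop}
\label{reduction}
Put $\kappa=(1+z^2/2n)^{-1}$. Over the interior of the simplex, an $O(p)^k$-invariant hypersurface of $S^n$ is minimal if and only if its image in $V\times\R$ is $\phi_\ep$-minimal for the metric $g_\ep$, where
\[
g_\ep=\kappa\sum_i\frac{dx_i^2}{1+\ep x_i}+\kappa^2dz^2,\qquad
\phi_\ep=-\frac{n-k}{2}\log\kappa-\frac{p-1}{2}\sum_i\log(1+\ep x_i).
\]
On compact sets, $g_\ep$ and $\phi_\ep$ extend smoothly to $\ep=0$. The metric $g_0$ is Euclidean, and
\[
\phi_0=\phi:=\frac{|x|^2}{2}+\frac{z^2}{4}.
\]
\end{prop}

\begin{proof}
If $\psi$ is the latitude, then $\cos^2\psi=\kappa$, and the round metric is
\[
2n\Big(d\psi^2+\cos^2\psi\sum_i\Big(\frac{ds_i^2}{4s_i}+s_i\,g_{S^{p-1}}\Big)\Big).
\]
So $g_\ep$ is the quotient metric, and $e^{-\phi_\ep}$ is a constant multiple of the volume of the orbits. The first assertion is thus the reduction of \cite{HL}. The second follows by expanding the logarithms and using $\sum x_i=0$.
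\end{proof}

Next we record some global formulae on the equator $S^{n-1}=\{X_0=0\}$. Until the end of the next proof, $\nabla$ and $\Delta$ refer to the equator, and $\|\cdot\|$ is the operator norm.

\begin{prop}
\label{global}
We have $\Delta x_i=-x_i$, $\sum_i|\nabla x_i|^2\leq k$ and $\|\nabla^2x_i\|\leq1$. Consequently, where $r\geq1$,
\begin{equation}
\label{rbounds}
|\nabla r|^2\leq k,\qquad\|\nabla^2r\|\leq2k,\qquad\Delta r\leq-r+k.
\end{equation}
The graph $\Sigma=\{z=f\}$ over a domain in the equator is minimal if and only if $Q_ff=0$, where $W=1+|\nabla f|^2+f^2/2n$ and
\[
Q_fv=\Delta v-\frac{\nabla^2v(\nabla f,\nabla f)}{W}+\frac1{2n}\Big(n-1-\frac{|\nabla f|^2}{W}\Big)v.
\]
In that case $\nu=W^{-1/2}$ satisfies $\Delta_\Sigma\nu+|A|^2\nu=0$. Moreover, any function $v$ on the equator, pulled back to $\Sigma$, satisfies
\begin{equation}
\label{lapgraph}
\Delta_\Sigma v=\Big(1+\frac{f^2}{2n}\Big)\Big(\Delta v-\frac{\nabla^2v(\nabla f,\nabla f)}{W}+\frac{f\langle\nabla v,\nabla f\rangle}{nW}\Big).
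\end{equation}
\end{prop}

\begin{proof}
Each $x_i$ is a spherical harmonic of degree two. Direct differentiation gives $\langle\nabla x_i,\nabla x_j\rangle=k(s_i\delta_{ij}-s_is_j)$ and $\|\nabla^2x_i\|\leq\ep/2$. Then \eqref{rbounds} follows from
\[
r\nabla^2r=\sum x_i\nabla^2x_i+\sum dx_i^2-dr^2.
\]

The cone over $\Sigma$ is the Euclidean graph of a function $U(X)$, homogeneous of degree one, with $1+|DU|^2=W$. The equation $Q_ff=0$ is the minimal surface equation for $U$, and $\nu$ is the vertical component of the unit normal. On a minimal graph, the Laplacian of a function of $X$ is $(\delta_{ab}-U_aU_b/W)\partial_a\partial_b$. Applying this to a function homogeneous of degree zero gives \eqref{lapgraph}.
\end{proof}

From now on, a \emph{soliton} is a $\phi$-minimal hypersurface of the Euclidean space $V\times\R$. A graph $z=f(x)$ is a soliton precisely when
\begin{equation}
\label{limiteq}
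P(Df):D^2f-x\cdot Df+\tfrac12f=0,\qquad P(\xi)=I-\frac{\xi\otimes\xi}{1+|\xi|^2}.
\end{equation}
The Jacobi operator of a soliton with unit normal $N$ is $L=\Delta-\nabla\phi\cdot\nabla+|A|^2+D^2\phi(N,N)$.

Consider the hypersurface obtained by rotating a curve $(r(s),z(s))$ about the $z$-axis, where $r_s=\sin\theta$ and $z_s=\cos\theta$. Its weighted area is a constant multiple of $\int w(r)e^{-z^2/4}ds$, where
\[
w(r)=r^me^{-r^2/2}.
\]
Note that $w$ attains its maximum at $\sqrt m$. Taking the first variation and linearising it gives the following.

\begin{prop}
\label{rotational}
The hypersurface is a soliton if and only if
\begin{equation}
\label{ode}
\theta_s=\Big(\frac mr-r\Big)\cos\theta+\frac z2\sin\theta.
\end{equation}
In that case $E:=w(r)\cos\theta$ satisfies
\begin{equation}
\label{energy}
E_s=-\frac z2\,w(r)\sin^2\theta.
\end{equation}
Where the curve is a graph $r=u(z)$, equation \eqref{ode} reads
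\begin{equation}
\label{ueq}
\theta_z=\frac{u''}{1+u'^2}=\frac mu-u+\frac z2u'.
\end{equation}
Where it is a graph $z=\om(r)$, with $\beta=\arctan\om'$, it reads
\begin{equation}
\label{omeq}
\beta'=H:=\Big(r-\frac mr\Big)\om'-\frac\om2.
\end{equation}
If $Y$ is a spherical harmonic of degree $j$ on the unit sphere of $V$, and $\psi$ is a function on the curve, then $L(\psi Y)=(L_j\psi)Y$. On a graph $r=u(z)$,
\begin{equation}
\label{Lj}
L_j(v\cos\theta)=\cos\theta\left[\Big(\frac{v'}{1+u'^2}\Big)'-\frac z2v'+\Big(1-\frac{j(j+m-1)-m}{u^2}\Big)v\right].
\end{equation}
\end{prop}

\section{Construction of a soliton with two folds}
\label{folds}

For $t\geq0$, let $\Gamma_t$ be the solution of \eqref{ode} which leaves the axis perpendicularly at $(0,-t)$. Near the axis it is the profile of the smooth radial solution of \eqref{limiteq} with $f(0)=-t$. It depends smoothly on $t$, and $\Gamma_0$ is the line $z=0$.

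Let $t>0$. Then $E$ vanishes initially and increases while $z<0$, so $\Gamma_t$ begins as a graph $r=u_t(z)$. Let $(-t,Z_t)$ be the maximal interval of this graph on which $r>0$ and $\cos\theta>0$. We often omit the subscript $t$, and we call the critical points of $u$ \emph{folds}.

\begin{lemma}
\label{basic}
We have $Z>0$. Every fold is nondegenerate, with $u>\sqrt m$ at local maxima and $u<\sqrt m$ at local minima. If there are finitely many folds, then $Z=\infty$ if and only if $u(z)\to\infty$ as $z\uparrow Z$.
\end{lemma}

\begin{proof}
A positive lower bound for $E$ keeps $r$ in a compact subset of $(0,\infty)$ and keeps $\cos\theta$ away from zero. Hence $Z>0$. The assertion about folds follows from \eqref{ueq}, because $u$ is not the constant solution $\sqrt m$.

With finitely many folds, $u$ is eventually monotone. Suppose that $Z=\infty$ and that $u$ has a finite limit. Integrate \eqref{ueq} against $dz/z$ over $[1,Y]$ and let $Y\to\infty$. The left-hand side stays bounded, as one sees by integrating by parts, and so does the last term. The limit of $u$ must therefore be $\sqrt m$. But $E\leq w(\sqrt m)$, and $E$ is strictly decreasing for $z>0$. Thus $|u'|$ is eventually bounded away from zero, which is absurd.

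Suppose instead that $u\to\infty$ and $Z<\infty$. Then the curve ends as an increasing graph $z=\om(r)$ with $\om\to Z>0$. Integrating \eqref{omeq} against $dr/r$, every term stays bounded except the last, which diverges.
\end{proof}

The next estimate is what allows us to control all harmonics of degree at least three.

\begin{lemma}
\label{amplitude}
If $u$ has at least two folds, then its value $R$ at the first fold satisfies $R^2<2m+6$.
\end{lemma}

\begin{proof}
Suppose $R^2\geq2m+6$. Leave the first fold in a direction in which $\zeta=|z|$ increases. In either direction, $r$ decreases monotonically to below $\sqrt m$. Along this arc, with $\alpha=|\theta|$, we have
\[
\frac{d\alpha}{d\zeta}=r-\frac mr+\frac\zeta2\tan\alpha,\qquad\frac{dE}{dr}=\frac\zeta2\,w(r)\sin\alpha.
\]
In particular, $E$ decreases from its initial value $w(R)$.

Put $\lambda=R-m/R$. Our assumption gives $\lambda\geq R/2+3/R\geq\sqrt6$ and $R-\sqrt m\geq\sqrt3$. The function $-w'/w=r-m/r$ is concave and vanishes at $\sqrt m$, so
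\[
w(R-y)\geq w(R)\exp\Big[\lambda\Big(y-\frac{y^2}{2\sqrt3}\Big)\Big]\qquad\text{for }0\leq y\leq\sqrt3.
\]
For $\frac12\leq y\leq\sqrt3$ the right-hand side exceeds $2w(R)$. Since $E\leq w(R)$, we have $\alpha>\pi/3$ there.

Let $\zeta_*$ be the value of $\zeta$ when $\alpha$ first reaches $\pi/3$. The equation for $\alpha$ gives $\pi/3\leq\lambda\zeta_*+\frac{\sqrt3}{4}\zeta_*^2$, which forces $\zeta_*>0.9/\lambda$.

The mean value of $y-y^2/(2\sqrt3)$ over $[\frac12,\sqrt3]$ exceeds $0.7$. Integrating the equation for $E$ over this range and using Jensen's inequality, we find
\[
1\geq\frac{0.45}{\lambda}\cdot\frac{\sqrt3}{2}\Big(\sqrt3-\frac12\Big)e^{0.7\lambda}\geq0.48\,\frac{e^{0.7\lambda}}{\lambda}.
\]
The last expression is increasing for $\lambda\geq\sqrt6$ and exceeds $1.08$ at $\lambda=\sqrt6$. This is a contradiction.
\end{proof}

Define two disjoint sets of parameters by
\begin{align*}
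\ca&=\{t>0:\ u_t\text{ has at least three folds}\},\\
\ce&=\{t>0:\ u_t\text{ has exactly two folds and }Z_t=\infty\}.
\end{align*}
The set $\ca$ is open. Each $t\in\ce$ gives a complete embedded soliton diffeomorphic to $\R^{m+1}$.

\begin{prop}
\label{shooting}
There is a compact interval $J\subset\ce$, possibly a single point, such that every neighbourhood of $J$ contains points $t_-<\min J$ and $t_+>\max J$ with $t_-\notin\ca\cup\ce$ and $t_+\in\ca$.
\end{prop}

\begin{proof}
\emph{Small $t$ do not lie in $\ca\cup\ce$.} As $t\downarrow0$, the curve $\Gamma_t$ converges locally to the line $z=0$. So $u_t$ passes $\sqrt{2m+6}$ before any fold, and Lemma \ref{amplitude} applies.

\emph{Large $t$ lie in $\ca$.} Fix a small $\delta>0$ and a large $Y$. Suppose $u\leq\sqrt m-\delta$ on $(-t,-Y]$. Then $u$ is increasing there, and $\theta_z\geq c+zu'/2$ with $c=c(\delta)>0$. Integrating against $dz/|z|$ gives
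\[
\frac{\pi}{2Y}\geq c\log\frac tY-\frac{\sqrt m}{2}.
\]
For large $t$ this is false, so $u$ reaches $\sqrt m-\delta$ before $z=-Y$. By \eqref{energy},
\[
w(\sqrt m)\geq\frac Y2\int_{\sqrt m-2\delta}^{\sqrt m-\delta}w\sin\theta\,dr.
\]
Thus $\sin\theta\leq C/(\delta Y)$ at some point of this range. Since $E$ increases until $z=0$, letting $Y\to\infty$ and then $\delta\to0$ shows that $E|_{z=0}\to w(\sqrt m)$ as $t\to\infty$. In other words, $(u_t(0),u_t'(0))\to(\sqrt m,0)$.

After normalisation, $u_t-\sqrt m$ therefore subconverges locally smoothly on $\R$ to a nonzero solution of $v''-\frac z2v'+2v=0$. Its derivative $y$ is a nonzero solution of $y''-\frac z2y'+\frac32y=0$. One solution of this equation is $h=z^3-6z$. For any independent solution, $(y/h)'$ is a nonzero multiple of $e^{z^2/4}/h^2$, so $y$ vanishes in each of the four nodal intervals of $h$. In either case $y$ has at least three simple zeros, and hence $t\in\ca$ for large $t$.

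\emph{The set $\ca\cup\ce$ is closed.} Let $t_i\in\ca\cup\ce$ converge to $t\notin\ca$. Then $t>0$, and $u=u_t$ has at most two folds. Let $l$ be its limit at $Z$. There are three cases.

If $l=\infty$, then $Z=\infty$, and $u$ has no folds or two. In the first case the first maxima of $u_{t_i}$ tend to infinity, contrary to Lemma \ref{amplitude}. So $t\in\ce$.

If $0<l<\infty$, then $Z<\infty$, and $\Gamma_t$ extends through a point at which $\cos\theta=0$ and $|\theta_s|=Z/2>0$. The graph $u_{t_i}$ then also ends at a finite height, with at most two folds, for large $i$. This is impossible.

If $l=0$, then $Z<\infty$ and $u$ has one fold. For large $i$, the second fold of $u_{t_i}$ occurs at a height at least $Z/2$, and at a radius $r_i\to0$. After it, $u_{t_i}$ increases past $\sqrt m$ with $E\leq w(r_i)\to0$. Thus $\sin\theta\to1$ uniformly on the part of this arc where $\sqrt m/2\leq r\leq\sqrt m$. Now \eqref{energy} gives
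\[
w(r_i)\geq\frac Z4\int_{\sqrt m/2}^{\sqrt m}w\sin\theta\,dr,
\]
and the right-hand side does not tend to zero. So this case is impossible too.

It follows that $t_*=\inf\ca$ is positive and lies in $\ce$. We take $J$ to be the connected component of $(\ca\cup\ce)\cap(0,t_*]$ containing $t_*$.
\end{proof}

We turn to the end of the soliton. Let $\rho$ satisfy $\rho-m/\rho\geq2$ and $\rho^2\geq2m$.

\begin{lemma}
\label{ends}
Solutions of \eqref{omeq} have the following properties.
\begin{enumerate}
\item[(i)] If $\om'>0$ on an interval $(r_*,\infty)$, then $\om''<0$ there. Equivalently, $(r-m/r)\om'<\om/2$.
\item[(ii)] If $\om_1(\rho)=\om_2(\rho)$ and $\beta_1(\rho)>\beta_2(\rho)$, then for $r\geq\rho$, and as long as both solutions exist, $\om_1-\om_2$ increases and $\beta_1-\beta_2$ grows at least exponentially.
\item[(iii)] For each $c>0$ there is exactly one solution $\om_c$ on $[\rho,\infty)$ with $\om_c(\rho)=c$. It satisfies $\om_c'>0$ and depends continuously on $c$.
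\end{enumerate}
\end{lemma}

\begin{proof}
Differentiating \eqref{omeq} gives
\[
H'=\Big(r-\frac mr\Big)(1+\om'^2)H+\Big(\frac12+\frac m{r^2}\Big)\om'.
\]
Suppose $\om'>0$ and $H\geq0$ at some point. Then $H$ is positive afterwards, and increasing once $r>\sqrt m$. This makes $\beta$ unbounded, which proves (i).

For (ii), put $\hat\om=\om_1-\om_2$ and $\hat\beta=\beta_1-\beta_2$. While $\hat\beta>\max(\hat\om,0)$, we have $\hat\om'\geq\hat\beta$, and so $\hat\beta'\geq2\hat\om'-\hat\om/2\geq\frac32\hat\om'$. The inequality $\hat\beta>\max(\hat\om,0)$ therefore persists, and (ii) follows.

For (iii), consider the interval of initial angles for which $\beta>0$ and $H<0$. A solution can leave this region through $\beta=0$ or through $H=0$. Both exits are transversal, and they occur for initial angles near the respective ends of the interval. By connectedness some solution never leaves, and it exists for all $r\geq\rho$. Uniqueness follows from (ii), and continuity follows from uniqueness.
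\end{proof}

For $t\in\ce$, the arc after the second fold is an increasing graph $z=\om^t(r)$, which we call the \emph{last sheet}. By (i), for $r>\sqrt m$ the function $\om^t$ is positive and $\om^t/(r^2-m)^{1/4}$ is decreasing. Since $J$ is compact, we may assume, by taking $\rho$ large, that
\[
\rho>\sqrt{2m+6}+1\qquad\text{and}\qquad0<c(t):=\om^t(\rho)<\rho^{2/3}\quad\text{for }t\in J.
\]

For $t$ close enough to $J$, the curve $\Gamma_t$ also has two folds followed by a sheet $z=\om^t(r)$ which extends beyond $r=\rho+1$, and the same bounds hold for $c(t)$. Define
\[
d(t)=\om^t(\rho+1)-\om_{c(t)}(\rho+1).
\]
We apply (ii) to these two solutions.
\begin{itemize}
\item If $d(t)=0$, they coincide, and $t\in\ce$.
\item If $d(t)>0$, the angle of $\om^t$ stays positive and tends to $\pi/2$ at a finite radius. By Lemma \ref{basic} this happens at a finite height, so $t\in\ca$.
\item If $d(t)<0$, the angle reaches $0$ at a finite radius. There the graph $u_t$ ends, so $t\notin\ca\cup\ce$.
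\end{itemize}
Hence for $t_\pm$ as in Proposition \ref{shooting} and close to $J$,
\begin{equation}
\label{sign}
d(t_-)<0<d(t_+).
\end{equation}

\begin{prop}
\label{stable}
For $t\in\ce$ there is a function $\Psi$ on $\Gamma_t$ which is positive away from the axis, comparable to $r$ near the axis, and satisfies $L_j\Psi<0$ for every $j\geq3$. It is $C^1$, and smooth except at the second fold, where the inequality holds from both sides.
\end{prop}

\begin{proof}
Let $z_2$ be the second fold. Put $\Psi=v\cos\theta$, where $v=u(z_2)$ for $z\leq z_2$ and $v=u$ for $z\geq z_2$. This is $C^1$ because $u'(z_2)=0$. It is comparable to $r$ near the axis because $\theta_s=-t/(2m+2)$ there.

For $j\geq3$ we have $j(j+m-1)-m\geq2m+6$. On $z\leq z_2$, the bracket in \eqref{Lj} is therefore negative by Lemma \ref{amplitude}. On $z\geq z_2$ we have $u''\geq0$ by Lemma \ref{ends}(i), and so
\[
\Big(\frac{u'}{1+u'^2}\Big)'\leq\frac{u''}{1+u'^2}.
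\]
By \eqref{ueq}, the bracket is then at most $m/u-(2m+6)/u<0$.
\end{proof}

Suppose $\psi Y$ is a smooth Jacobi field near the axis, where $Y$ has degree $j\geq3$. Then $\psi=O(r^j)$, so $\psi/\Psi\to0$ at the axis. By the maximum principle, $|\psi|/\Psi$ has no positive local maximum. Thus
\begin{equation}
\label{increasing}
\psi\equiv0\quad\text{or}\quad|\psi|/\Psi\text{ is strictly increasing along }\Gamma_t.
\end{equation}

\section{The end as a space-time track}
\label{track}

In \eqref{limiteq}, the term $x\cdot Df$ is the derivative with respect to $\log r$, while the second derivative with respect to $\log r$ carries a coefficient of size at most $r^{-2}$. As on the space-time of \cite{CT}, we therefore expect to be able to solve forwards from given initial data, with $\log r$ as time. We now prove this on the sphere itself, with estimates independent of $p$.

Fix $\alpha\in(0,1)$. Let $\cd$ be the open convex set of $S_k$-invariant $C^{2,\alpha}$ functions $g$ on $\{x\in V:r=\rho\}$ such that $\|g-c\|_{C^2}<1$ for some constant $c$ with $|c|<\rho$. Let $\Omega=\{r\geq\rho\}\subset S^{n-1}$, which is a smooth compact domain when $p$ is large.

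\begin{prop}
\label{exterior}
There is $\Lambda=\Lambda(k)\geq1$ such that the following holds if $\rho$ is sufficiently large depending on $k$, and $p$ is sufficiently large depending on $\rho$ and $k$. For every $g\in\cd$ there is a unique $O(p)^k\rtimes S_k$-invariant $f\in C^{2,\alpha}(\Omega)$ with $Q_ff=0$ and $f|_{\partial\Omega}=g$. It depends continuously on $g$, and
\[
|f|\leq2r,\qquad W\leq\Lambda^2.
\]
\end{prop}

\begin{proof}
Let $f$ be any such solution. The zeroth order coefficient of $Q_f$ lies in $[0,\frac12]$. So by \eqref{rbounds}, for large $\rho$,
\[
Q_f(r-\rho)\leq Q_fr\leq-\frac r2+3k\leq-\frac r4.
\]
Thus $r$ is a positive strict supersolution, the maximum principle holds for $Q_f$, and $|f|\leq2r$.

Extend $g$ to a function $f_0$ of $x$ which equals $c$ for $r\geq\rho+1$, and whose first two derivatives on $V$ are bounded in terms of $k$. By Proposition \ref{global}, $|Q_ff_0|\leq C_0r$ with $C_0=C_0(k)$. The maximum principle gives $|f-f_0|\leq4C_0(r-\rho)$. This bounds $|\nabla f|$ on $\partial\Omega$ in terms of $k$ alone. For large $p$ we also have $f^2/2n\leq1$ there, so $W\leq\Lambda(k)^2$ on $\partial\Omega$. Since $\nu=W^{-1/2}$ is superharmonic on the graph $\Sigma$, the same bound holds throughout $\Omega$.

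We claim that $\Sigma$ is strictly stable. By \eqref{rbounds} and \eqref{lapgraph}, for large $\rho$,
\[
\Delta_\Sigma\log r\leq-\frac12,\qquad|\nabla^\Sigma\log r|^2\leq\frac{\Lambda^2k}{\rho^2}.
\]
Put $a=1-\frac1{2\Lambda}$ and $\mu=\nu-\frac1{2\Lambda}$. Then $0<\mu\leq a\nu$, and so
\[
a\,\Delta_\Sigma\log\mu\leq-|A|^2-a|\nabla^\Sigma\log\mu|^2.
\]
We also have $|a\xi+\eta|^2\leq a|\xi|^2+|\eta|^2/(1-a)$ for any vectors $\xi$ and $\eta$. Therefore $\chi=\mu^ar^2$ satisfies
\[
\frac1\chi\Big(\Delta_\Sigma+|A|^2+\frac{n-1}{2n}\Big)\chi\leq-\frac12+\frac{8\Lambda^3k}{\rho^2}<0
\]
for large $\rho$. The Jacobi operator of $\Sigma$ thus has a positive strict supersolution, and its Dirichlet problem is invertible.

Consider the map which sends an invariant solution to its boundary values in $\cd$. It is a local homeomorphism by the implicit function theorem, and it is proper by our $C^1$ bound and elliptic estimates. It is therefore a covering of the connected set $\cd$. By the maximum principle its fibre over $0$ is $\{0\}$, so it is a homeomorphism.
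\end{proof}

We call a solution of \eqref{limiteq} on $\{x\in V:r\geq\rho\}$ \emph{tame} if $|f|\leq2r$ and $|Df|\leq\Lambda$. Proposition \ref{reduction} and elliptic estimates give the following compactness property.

\begin{quote}
$(*)$ Suppose $p_i\to\infty$, and $g_i\in\cd$ is bounded in $C^{2,\alpha}$. Then the corresponding solutions, viewed as functions of $x$, subconverge to a tame solution. The convergence is $C^2$ on compact subsets of $\{r\geq\rho\}$ and smooth on compact subsets of $\{r>\rho\}$.
\end{quote}

\begin{lemma}
\label{comparison}
Suppose $\rho$ is sufficiently large and $0<c\leq\rho^{2/3}$. If $f$ is tame, with boundary values $g$, then
\[
|f-\om_c|\leq\frac{r^2}{\rho^2}\sup|g-c|.
\]
Moreover, $r^2$ and $r^3$ are strict supersolutions of the linearisation of \eqref{limiteq} at $\om_c$.
\end{lemma}

\begin{proof}
Write $\om=\om_c$. Lemma \ref{ends} and \eqref{omeq} give
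\[
0<\om'<\frac\om r\leq\rho^{-1/3},\qquad-\om<\om''<0.
\]
Hence $|D^2\om|\leq C\rho^{-1/3}r$. The map $P$ is globally Lipschitz, so $v=f-\om$ solves
\[
Mv:=P(Df):D^2v+(B-x)\cdot Dv+\tfrac12v=0,
\]
where $|B|\leq r/2$ if $\rho$ is large. The linearisation at $\om$ has the same form. For $q=2,3$ and large $\rho$,
\[
Mr^q\leq q(q+m-1)r^{q-2}-\frac{q-1}{2}r^q<0.
\]
Since $v/r^2\to0$ at infinity, the maximum principle gives the estimate.
\end{proof}

We now fix $\rho$, depending only on $k$, so that all the requirements above are met.

\section{The relationship between the soliton and minimal hyperspheres}
\label{match}

In this section we prove Theorem \ref{mainthm}. We perturb a compact piece of the soliton, continue it using Proposition \ref{exterior}, and match the two solutions across the annulus $\mathbb A=\{\rho\leq r\leq\rho+1\}\subset V$.

Let $\cx$ be the space of $S_k$-invariant $C^{2,\alpha}$ functions of mean zero on $\{r=\rho+1\}$. Let $\Pi$ denote restriction to this sphere followed by subtraction of the mean. The invariant polynomials on $V$ of degree at most two are spanned by $1$ and $r^2$. Consequently, \emph{the elements of $\cx$ involve only spherical harmonics of degree at least three}.

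For $t$ near $J$, let $\Sigma_t$ be the compact disc obtained by rotating $\Gamma_t$, up to the point at which its last sheet reaches $r=\rho+1$. Choose a rotationally invariant vector field transversal to $\Sigma_t$, depending smoothly on $t$, which is vertical near the axis and over $\mathbb A$. We describe nearby discs as graphs along this field.

\begin{lemma}
\label{interior}
For $t$ near $J$, for small $b\in\cx$, and for small $\ep\geq0$, there is an $S_k$-invariant $\phi_\ep$-minimal disc $\Sigma(t,b,\ep)$ in $(V\times\R,g_\ep)$ with the following properties.
\begin{enumerate}
\item[(i)] It depends in a $C^1$ manner on the parameters, and $\Sigma(t,0,0)=\Sigma_t$.
\item[(ii)] Its part over $\mathbb A$ is a graph $z=\fin(t,b,\ep)$, with $\Pi\fin=b$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prescribe $\Pi\fin=b$, and we require the disc to pass through $(0,-t)$. Let $t\in J$. The linearised problem on $\Sigma_t$ prescribes $L\psi$, the value of $\psi$ on the axis, and the part of its boundary values with mean zero. It is a finite rank perturbation of the Dirichlet problem, and so is Fredholm of index zero on invariant functions.

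Decompose an element of the kernel into spherical harmonics. The radial component is regular and vanishes on the axis, so it is zero by uniqueness for its ordinary differential equation. Every other component has degree at least three and vanishes on the boundary, so it is zero by \eqref{increasing}. The lemma follows from the implicit function theorem, applied uniformly over the compact set $J$.
\end{proof}

The restriction of $\fin(t,b,\ep)$ to $r=\rho$ differs from the constant $c(t)$ by $O(\|b\|+\ep)$ in $C^{2,\alpha}$, so it lies in $\cd$. For $\ep=\sqrt{2/p}$, let $\fex$ be the solution from Proposition \ref{exterior} with these boundary values. Define
\[
K_p(t,b)=\Pi\fex,\qquad
d_p(t,b)=\text{the mean of }\fin-\fex\text{ over }\{r=\rho+1\}.
\]
Both maps are continuous, and $K_p$ is compact by interior estimates. By $(*)$ and Lemma \ref{comparison},
\begin{equation}
\label{dp}
|d_p(t,b)-d(t)|\leq C\|b\|+o(1)\qquad\text{as }p\to\infty,
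\end{equation}
uniformly in $t$ and $b$. We wish to solve $d_p=0$ and $K_p=b$.

\begin{lemma}
\label{nofixed}
There are a neighbourhood $J'$ of $J$ and a number $\delta_0>0$ with the following property. Suppose $t\in J'$, $\|b\|\leq\delta_0$ and $\sigma\in[0,1]$. Suppose $f$ is a tame solution with $f=\fin(t,b,0)$ on $r=\rho$, and $b=\sigma\Pi f$. Then $b=0$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $(t_i,b_i,\sigma_i,f_i)$ with $t_i\to t\in J$, $\sigma_i\to\sigma$ and $0<\|b_i\|\to0$. By Lemmas \ref{interior} and \ref{comparison}, the functions
\[
v_i=\frac{f_i-\om_{c(t_i)}}{\|b_i\|}
\]
satisfy $|v_i|\leq Cr^2$, and their boundary values are bounded in $C^{2,\alpha}$. By elliptic estimates they subconverge to a solution $v$ of the linearisation of \eqref{limiteq} at $\om^t=\om_{c(t)}$, with $|v|\leq Cr^2$. The convergence is smooth near $r=\rho+1$. Hence $b_i/\|b_i\|=\sigma_i\Pi v_i$ converges in $\cx$ to $b_\infty=\sigma\Pi v$, which has norm one.

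Differentiating $\Sigma(t,\cdot,0)$ at $0$ in the direction $b_\infty$ gives a Jacobi field on $\Sigma_t$. Let $\tilde v$ be the corresponding vertical displacement over $\mathbb A$. Then $\tilde v=v$ on $r=\rho$, and $\Pi\tilde v=b_\infty$.

Choose a spherical harmonic, of degree $j\geq3$, along which $b_\infty$ has a nonzero component. Let $v_j(r)$ and $\tilde v_j(r)$ be the corresponding components of $v$ and $\tilde v$. On the last sheet, normal and vertical displacements differ by the factor $\sin\theta$, up to sign. So $\bar\Psi=\Psi/\sin\theta$ is a positive strict supersolution of the equation satisfied by $v_j$. By Lemma \ref{comparison}, so is $r^3$. For every $\eta>0$, the maximum principle now gives
\[
|v_j|\leq\frac{|v_j(\rho)|}{\bar\Psi(\rho)}\bar\Psi+\eta r^3\qquad\text{on }[\rho,\infty).
\]
Letting $\eta\downarrow0$ and then using \eqref{increasing}, we find
\[
\frac{|v_j|}{\bar\Psi}(\rho+1)\leq\frac{|v_j|}{\bar\Psi}(\rho)=\frac{|\tilde v_j|}{\bar\Psi}(\rho)<\frac{|\tilde v_j|}{\bar\Psi}(\rho+1)=\sigma\frac{|v_j|}{\bar\Psi}(\rho+1).
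\]
This is impossible, since $\sigma\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Choose $t_\pm$ satisfying \eqref{sign}, with $[t_-,t_+]\subset J'$. By \eqref{dp}, we can then choose $\delta\in(0,\delta_0]$ such that for large $p$,
\[
d_p(t_-,b)<0<d_p(t_+,b)\qquad\text{whenever }\|b\|\leq\delta.
\]

Consider any solutions of $b=\sigma K_p(t,b)$ with $t\in[t_-,t_+]$, $\|b\|\leq\delta$ and $\sigma\in[0,1]$, along a sequence $p\to\infty$. By $(*)$ they subconverge, with $b$ converging in norm, to data as in Lemma \ref{nofixed}. Hence $b\to0$. In particular, for large $p$ there are no such solutions with $\|b\|=\delta$.

It follows that for large $p$, the homotopy
\[
(t,b)\mapsto\big(d_p(t,b),\ b-\sigma K_p(t,b)\big),\qquad\sigma\in[0,1],
\]
has no zero on the boundary of $[t_-,t_+]\times\{\|b\|\leq\delta\}$. At $\sigma=0$, its Leray--Schauder degree is that of $d_p(\cdot,0)$, namely one. So at $\sigma=1$ it has a zero $(t_p,b_p)$. For these parameters, $\fin=\fex$ on both components of $\partial\mathbb A$.

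We have seen that $b_p\to0$. Any sequence $p\to\infty$ has a subsequence along which $t_p\to t$, and then $d(t)=0$ by \eqref{dp}. By $(*)$ and Lemma \ref{comparison}, both $\fin$ and $\fex$ converge to $\om_{c(t)}$ in $C^2(\mathbb A)$ along this subsequence. Their difference solves a linear equation whose coefficients converge uniformly to those of the linearisation at $\om_{c(t)}$. For large $p$, this equation has the positive strict supersolution $r^2$. We conclude that $\fin=\fex$ on $\mathbb A$ for all sufficiently large $p$.

The preimage of $\Sigma(t_p,b_p,\ep)$ in $S^n$ and the graph of $\fex$ over $\Omega$ therefore fit together to form a smooth closed invariant hypersurface $\Sigma$. It is minimal by Propositions \ref{reduction} and \ref{exterior}. It is embedded, because it is a graph over $r\geq\rho$, and over $r\leq\rho+1$ its image is a small perturbation of the embedded disc $\Sigma_t$.

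The profile of $\Sigma_t$ is an embedded arc joining the two sides of the strip $[0,\rho+1]\times\R$, and it is graphical over $r$ near both ends. Its folds can be removed by an isotopy supported in $r<\rho$. The same is therefore true of $\Sigma(t_p,b_p,\ep)$. Over $r\leq\rho+1$, the map $(x,z)$ is a trivial bundle with fibre $(S^{p-1})^k$, so this isotopy lifts to $S^n$. It carries $\Sigma$ to a graph over the whole equator. Hence $\Sigma$ is isotopic to the equator.

Finally, $u_t$ crosses the value $\sqrt m$ transversally three times. So $\Sigma$ crosses certain open meridians of $S^n$ transversally three times. An equator either contains an open meridian or meets it at most once. Thus $\Sigma$ is not an equator.
\end{proof}

\section{Counting hyperspheres}
\label{count}

We finish by showing that different factorisations of $n$ give different hyperspheres.

\begin{prop}
\label{symmetry}
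The Lie algebra of the group of isometries of $S^n$ which preserve $\Sigma$ is $\mathfrak{so}(p)^k$.
\end{prop}

\begin{proof}
This Lie algebra $\mathfrak h$ contains $\mathfrak{so}(p)^k$ and is invariant under $O(p)^k\rtimes S_k$. As a representation of $O(p)^k$, the complement of $\mathfrak{so}(p)^k$ in $\mathfrak{so}(n+1)$ is the sum of the pairwise inequivalent irreducible representations $\R^p_i$ and $\R^p_i\otimes\R^p_j$, for $i<j$. The group $S_k$ permutes each of these two families transitively, and brackets of the first family generate the second.

If $\mathfrak h$ were larger than $\mathfrak{so}(p)^k$, it would therefore contain $\mathfrak{so}(n)$. Then $\Sigma$ would be a sphere of constant latitude, and would meet each meridian only once.
\end{proof}

\begin{proof}[Proof of Corollary \ref{density}]
The dimension of $\mathfrak{so}(p)^k$ is $n(p-1)/2$. For fixed $n$, the hyperspheres arising from different values of $k$ are therefore not congruent.

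Let $F$ be a finite set of odd primes. By Theorem \ref{mainthm}, every sufficiently large $n$ which is divisible by at least $\ell$ elements of $F$ has the required property. Divisibility by distinct primes $q$ gives independent events of density $1/q$, and $\sum1/q$ diverges. The density of this set of $n$ therefore tends to one as $F$ increases to the set of all odd primes.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} F.~J. Almgren, \emph{Some interior regularity theorems for minimal surfaces and an extension of Bernstein's theorem.} Ann. of Math. {\bf 84} (1966) 277--292.

\bibitem{An} S.~B. Angenent, \emph{Shrinking doughnuts.} In: Nonlinear diffusion equations and their equilibrium states, 3. Birkh\"auser (1992) 21--38.

\bibitem{CT} E. Cabezas-Rivas and P.~M. Topping, \emph{The canonical shrinking soliton associated to a Ricci flow.} Calc. Var. Partial Differential Equations {\bf 43} (2012) 173--184.

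\bibitem{Ch} S.-S. Chern, \emph{Differential geometry: its past and its future.} Actes du Congr\`es International des Math\'ematiciens (Nice, 1970), Tome 1, 41--53.

\bibitem{GT} D. Gilbarg and N.~S. Trudinger, \emph{Elliptic partial differential equations of second order.} Second edition, Springer (1983).

\bibitem{H1} W.-Y. Hsiang, \emph{Minimal cones and the spherical Bernstein problem, I.} Ann. of Math. {\bf 118} (1983) 61--73.

\bibitem{H2} W.-Y. Hsiang, \emph{Minimal cones and the spherical Bernstein problem, II.} Invent. Math. {\bf 74} (1983) 351--369.

\bibitem{HL} W.-Y. Hsiang and H.~B. Lawson, \emph{Minimal submanifolds of low cohomogeneity.} J. Differential Geom. {\bf 5} (1971) 1--38.

\bibitem{HS} W.-Y. Hsiang and I. Sterling, \emph{Minimal cones and the spherical Bernstein problem, III.} Invent. Math. {\bf 85} (1986) 223--247.

\bibitem{Il} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature.} Mem. Amer. Math. Soc. {\bf 108} (1994), no. 520.

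\bibitem{KM} S.~J. Kleene and N.~M. M{\o}ller, \emph{Self-shrinkers with a rotational symmetry.} Trans. Amer. Math. Soc. {\bf 366} (2014) 3943--3963.

\bibitem{Pe} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications.} arXiv:math/0211159 (2002).

\bibitem{To} P. Tomter, \emph{The spherical Bernstein problem in even dimensions and related problems.} Acta Math. {\bf 158} (1987) 189--212.

\end{thebibliography}

\end{document}
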